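# The Exact Memory Cost of Self-Stabilising Computational Fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** Aggregate programming relies on self-stabilisation: after arbitrary transient faults, the devices must return to the intended computational field. Known fragments of the field calculus give sufficient conditions for this property, but do not say which fields can be obtained when memory is scarce. This paper gives an exact answer. For networks of $n$ devices with $\ell$-bit identifiers and any constructible $b\ge\log\ell$, a field is computed by a deterministic self-stabilising program with $O(b)$ bits per device if and only if a Turing machine computes it in space $O(nb)$. The programs work on every connected graph under every fair asynchronous schedule, and a device sees only the set of its neighbours' states. In particular, for $\ell=\Theta(\log n)$, deterministic self-stabilising leader election takes $\Theta(\log\log n)$ bits per device on arbitrary graphs. This settles an open problem: the best previous bound was $O(\log\Delta+\log\log n)$, where $\Delta$ is the maximum degree.

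## 1 Introduction

Collective systems are often made of devices that are small, densely connected and exposed to faults. Their designer would like to specify a global outcome and obtain local rules that restore it after any perturbation, within the memory that the devices have.

The higher-order field calculus (HFC) of Viroli, Audrito, Damiani, Pianini and Beal [23] relates the global meaning of a program to its local execution. Its authors propose, as a next step, to isolate the programs that self-stabilise. Later work found a large self-stabilising fragment [22] and proved the calculus universal [2]. Neither result determines what can be computed resiliently within a given memory.

The question is also unresolved in the classical theory of self-stabilisation, even for the election of a leader. With $O(\log n)$-bit identifiers, a deterministic algorithm needs $\Omega(\log\log n)$ bits per device [7], and $O(\log\Delta+\log\log n)$ bits suffice [11]. On dense graphs the upper bound is $\Theta(\log n)$, exponentially larger than the lower bound. Blin, Gay and Ziccardi [8] list the optimal space for arbitrary graphs as open.

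This paper answers both questions, with three results.

1. For $b\ge\log\ell$, self-stabilising programs with $O(b)$ bits per device compute exactly the functions in $\mathrm{SPACE}(nb)$ (Theorem 5).
2. Hence fault recovery, asynchrony and the inability to tell neighbours apart together cost only a constant factor in memory (Corollary 6).
3. Leader election takes $\Theta(\log\ell)$ bits. The lower bound is that of [7], and it shows that the threshold in the first result cannot be lowered (Theorem 7).

These results concern memory only. The construction is slow, and no useful bound on its stabilisation time is claimed.

Section 2 discusses earlier work and the main difficulty, and Section 3 defines the model. Section 4 builds atomic local transactions, which Section 5 makes fair. Section 6 states the resulting properties, Section 7 gives an example, and Section 8 concludes. All proofs are in Appendix A.

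## 2 Related Work and Background

### 2.1 Self-stabilisation with little memory

Earlier work falls into four groups.

- *Self-stabilising fields.* The fragment of [22] guarantees convergence to a fixed state. Algorithms of this kind, called silent, need $\Omega(\log n)$ bits to elect a leader [14]. Our programs therefore fix their outputs but keep changing their internal states.
- *General transformers.* The constructions of [6, 12, 18] make broad classes of algorithms self-stabilising. They store identifiers, distances or execution histories, which take at least logarithmic memory in the worst case.
- *Compact algorithms with pointers.* The closest predecessor of Theorem 5 is due to Itkis and Levin [16, 17]. They show that randomised automata holding a constant number of pointers to neighbours can self-stabilise linear-space tasks. Awerbuch and Ostrovsky [5] use $O(\log^* n)$ bits per edge. Blin and Tixeuil compare identifiers piece by piece, on rings [10] and on general graphs [11]. A single pointer costs $\log\Delta$ bits, so none of these gives sublogarithmic memory on all graphs.
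- *Algorithms without pointers.* Emek and Keren [15] use a number of states linear in a known diameter bound. Blin, Petit and Tixeuil [9] build a breadth-first tree in constant space, given a root and synchronous rounds. Blin, Gay and Ziccardi [8] elect a leader with $O(\log\log n)$ bits in anonymous networks, using randomness and synchronous rounds.

We borrow several ideas. Spreading a long word over many devices comes from [5, 16], and restarting a simulation by a timer from [17]. We also use waves with extinction [21], bitwise elimination [3], "minimum plus one" counters [4], Dijkstra's counter argument [13], and the recursive evaluation of local algorithms [19]. The one external theorem needed is the clustering theorem of Rozhoň, Haeupler and Grunau [20].

### 2.2 Checking without pointers

A program with sublogarithmic memory must check its own consistency forever, and each check needs the cooperation of neighbours that it cannot name. If devices wait for one another using small clocks, a fault can create a cycle of waiting devices. If they do not wait, a fast region can starve the place where an error sits.

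We first build transactions that only guarantee progress *somewhere*. We then give a sparse set of devices large counters, so that those served too often stop asking. Such a device must keep verifying its reason for waiting, without competing for transactions. It does so inside a cluster of small diameter, where a check by any member serves all members.

The clusters depend on the counters, which seems circular. However, they are needed only if some device is starved, and then all counters eventually freeze. The clusters may therefore be computed arbitrarily slowly, and in very little space.

## 3 Memory-Bounded Field Programs

### 3.1 Programs and executions

A *network* is a finite connected undirected graph of $n$ devices. Each device has a distinct read-only identifier of $\ell\ge2$ bits and a read-only input. The *$k$-ball* of a device is the set of devices within distance $k$ of it.

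A *$b$-bit program* is an HFC expression

```
rep(x0) { (x) => step(uid(), sns-input(), x, nbr{x}) }
```

in which the state `x` has $b$ bits and determines the device's output. The function `step` depends on `nbr{x}` only through the *set* of states of the other neighbours. It is computed, for all $\ell$, by one algorithm working in space $O(b)$ with read-only access to its arguments. As is usual in self-stabilisation, memory is the size of the state. The platform's buffer of received messages is not counted.

In HFC, a value computed at one firing becomes visible through `nbr{x}` at the next firing. Accordingly, a *step* of a device consists of a *read* of its neighbours' states and a later *write* of its new state. A device *shows* the state that it last wrote. An *execution* is any interleaving of reads and writes in which every device performs infinitely many steps, one after another. Initial states and initially pending writes are arbitrary.

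This covers the fair evolutions of [23] on a fixed symmetric topology in which no neighbour's message is discarded. It also covers the state model with a weakly fair distributed daemon, where the activated devices all read and then all write.

### 3.2 Self-stabilisation

Fix a function $b=b(\ell)$, computable in space $O(b)$ from any $\ell$-bit string. Inputs and outputs have at most $b$ bits. A *field function* $f$ assigns an output to every device of every network.

A program *self-stabilises to $f$* if every execution has a finite prefix after which the outputs equal $f$, and remain so in every execution extending that prefix.

We write $f\in\mathrm{SPACE}(nb)$ if a deterministic Turing machine computes all the outputs in work space $O(nb)$. Its read-only input lists the identifiers in increasing order, the inputs, and the adjacency matrix.

## 4 Local Transactions

### 4.1 Specification

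A *task* of radius $\rho$ is a synchronous algorithm of $T$ rounds for a graph with a distinguished *initiator*. Each device first loads a $w$-bit work register from its variables. In each round it updates this register from its identifier, the round number, the register itself and the set of its neighbours' registers. Finally it overwrites some designated variables, the *data* of the task.

A *transaction* applies the task to the subgraph induced by the $\rho$-ball of an initiator. At any step, a device may *request* a transaction.

**Lemma 1 (Transactions).** *For every task there is a protocol, using $O(w+\log(\ell+\rho+T))$ additional bits, such that every execution satisfies the following.*

*(a) From some time on, data change only through correctly executed transactions. Every transaction finishes, and transactions that overlap in time have disjoint balls.*

*(b) If some device requests at infinitely many steps, there are infinitely many transactions.*

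*(c) A device that initiates infinitely many transactions requests at infinitely many steps.*

*(d) Suppose that every device is within distance $\rho$ of one that initiates infinitely many transactions. Then the execution has a prefix after which (a) holds in every continuation.*

By (a), we may treat transactions as atomic. The lemma does not promise that any particular device is served.

### 4.2 The race

Put $r=\rho+1$, $R=2r$, $E=2R$, $K=rE+1$ and $J=E+\ell+K$. A contender passes through the following stages.

| Stages | Name | Range |
|---|---|---|
| $1,\dots,E$ | warm-up | $R$ |
| $E+1,\dots,E+\ell$ | tournament | $R$ |
| $E+\ell+1,\dots,J$ | cool-down | $R$ |
| $J+1,\dots,M$ | body | $r$ |

The body contains the *active* stages $a_i=J+1+i(K+1)$ for $0\le i\le T+2$, and ends at $M=a_{T+2}+K$. The *value* of device $v$ at stage $s$ is $2s+\beta$. Here $\beta$ is bit $s-E$ of $v$'s identifier during the tournament, and $0$ otherwise. We write $r(z)$ for the range of the stage of a value $z$.

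Each device stores a value $z$ (or $0$ for none), a *depth* $d\le r(z)$ and an *echo* $e$. It is a *runner* if $z>0$ and $d=0$. A neighbour with $z>0$ and $d<r(z)$ *offers* the pair $(z,d+1)$. The best offer has the largest value and, among those, the least depth. A step proceeds as follows.

1. A runner that is offered no larger value *leaves its stage* if every neighbour shows its value $z$ with $e\ge r(z)-1$. It then moves to the next stage, or sets $z=0$ after stage $M$. Otherwise it stays in its stage. A runner always writes its own value for its resulting stage.
2. Any other device takes the best offer. If there is none, it becomes a runner at stage $1$ if it requests, and sets $z=0$ otherwise.
3. For the new pair $(z,d)$ with $z>0$, the device sets $e=\min\{r(z)-d,\ \min_u e'_u\}$. Here $u$ ranges over the neighbours, and $e'_u$ is $e_u+1$ if $u$ shows $z$, and $0$ otherwise.

Each device has two work registers, numbered $0$ and $1$. A step that writes the value of stage $a_0$ blanks both. A step that writes the value of stage $a_i$, $i\ge1$, with depth at most $\rho$, does the following:

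- for $i=1$, it loads register $1$, the initiator being the device of depth $0$;
- for $2\le i\le T+1$, it performs round $i-1$, computing register $i\bmod 2$ from the other register and ignoring blank neighbours;
- for $i=T+2$, it stores the data.

## 5 Fair Service

We use five instances of Lemma 1: one *main* instance and four *monitors*. All lengths and radii below are fixed polynomials in $\ell$.

### 5.1 Anchors, records and counters

The data of the main instance include an *anchor* flag, one *record bit* and three *colours* at each device. Let $L$ be the record length, fixed in Section 5.3, and put

$$\sigma=2L+1,\qquad \Lambda=2\sigma+1,\qquad m=\ell+2,\qquad N=2^m-1 .$$

The *zone* of an anchor $B$ is its $L$-ball. *Layer $j$* consists of the devices at distance $j$ from $B$. Bit $j$ of $B$'s *record*, for $1\le j\le L$, is the disjunction of the record bits in layer $j$. It is written by setting the whole layer. The first $m$ bits form the *counter* $x(B)\in[0,N]$.

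An anchor is *crowded* if another anchor lies within distance $\sigma$. It is *sound* if it is not crowded and each of its first $m$ layers holds equal bits. Two distinct anchors are *partners* if their distance is at most $\Lambda$.

The zone of an uncrowded anchor meets no other zone. If there is another anchor in the network, all its layers are non-empty, so it can store a full record.

The *counter step* of an anchor $B$ that has partners is:

1. replace $x(A)$ by $\min\{x(A),x(B)+1\}$ for every partner $A$;
2. let $\mu$ be the least counter of a partner, and set $x(B)=\mu+1$ if $\mu<N$. If $\mu=N$, the counter *wraps* to $0$.

At every step, each device also updates a variable $h$. It is $0$ at anchors, and elsewhere one more than the least $h$ of a neighbour, with values above $\sigma$ replaced by $\infty$. Once the anchors are fixed, $h$ converges to the truncated distance from them.

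### 5.2 Monitors

Each monitor runs on a subgraph, ignoring all other edges. Its task has radius $W+1$, where $W\ge\Lambda$ is fixed in Section 5.3. In a monitor, anchors always request and other devices never do. The data of a monitor are its flags.

The *zone monitor* runs on the devices with $h\le L$. The initiator raises its flag `faulty` if its ball contains another anchor, or if one of its first $m$ layers holds unequal bits. Otherwise it clears the flag.

For $k\in\{0,1,2\}$, *monitor $k$* runs on the edges whose ends have the same $k$-th colour, other than the blank colour $\bot$.

- If some device is at distance $W+1$ in this subgraph, the initiator raises its own flag $\mathtt{wide}_k$.
- Otherwise the ball is a whole component, and $\mathtt{wide}_k$ is cleared at all its anchors. Call an anchor *legible* if the component contains a path from it along which $h$ takes the values $0,1,\dots,m$. Legible anchors read their counters from the parts of their layers that they can reach. The flag $\mathtt{excused}_k$ is raised at each legible anchor that reads a larger counter than some other legible anchor, and cleared at all other anchors of the component.

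A device requests a main transaction exactly when $h=\infty$, or when it is an anchor that is `faulty`, has some $\mathtt{wide}_k$ raised, or has no $\mathtt{excused}_k$ raised.

### 5.3 Canonical colours

Given the anchors and their counters, call an anchor a *$k$-root* if its counter is congruent to $k$ modulo $3$. Each device within distance $\Lambda$ of a $k$-root belongs to the *cell* of the nearest one, with ties broken by least identifier. A cell contains every shortest path from its members to its root.

Contract the cells to obtain a graph $\Gamma_k$ on the $k$-roots. Colour $\Gamma_k$ by the network decomposition of [20], which uses $\ell+1$ colours and has monochromatic components of diameter at most $D=O(\ell^3)$. The *canonical $k$-th colour* of a device is the colour of its cell, or $\bot$ if it has no cell. Put $W=(2\Lambda+1)(D+1)$.

**Lemma 2 (Canonical colours).** *Every monochromatic component of a canonical colouring, for a colour other than $\bot$, has diameter at most $W$. The canonical colours of a device are determined by its $\kappa$-ball and the counters of the anchors in it, where $\kappa$ is polynomial in $\ell$ and $L$. They can be computed in space polynomial in $\ell$ and independent of $L$, given queries for the distance between two named devices and for whether a named device is a $k$-root.*

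Put $\rho_0=W+1+\kappa$. The *survey* of an anchor $B$ is a sequential machine that treats the $\rho_0$-ball of $B$ as the whole network. It computes the canonical colours of every device within distance $W+1$ of $B$, and writes them to that device. By locality, these are the canonical colours in the whole network.

The configuration of the survey is kept in $B$'s record, together with a cyclic step count whose period exceeds the number of configurations. The survey is reset whenever the count is zero.

We choose $L$ large enough for the counter, the survey, and $O(\ell)$ further bits. There is no circularity, since the space in Lemma 2 does not depend on $L$.

### 5.4 The main task

The main task has radius $\rho_0+\sigma$. Its initiator $c$ performs the first applicable action below, breaking ties by least identifier.

1. If a crowded anchor lies within distance $\rho_0$, remove its anchor flag.
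2. If a device within distance $\rho_0$ has no anchor within distance $\sigma$, make it an anchor.
3. If an anchor within distance $\rho_0$ is not sound, set its record to zero.
4. If $c$ is an anchor, perform a *service*. This consists of one counter step and one survey step, both omitted if $c$ has no partner, followed by one *application step*.

The first three actions are *repairs*. The application step, defined in Appendix A.5, does not alter anchors, counters, surveys or colours.

## 6 Properties of the Construction

The central property is that competition for transactions becomes fair.

**Lemma 3 (Fair service).** *In every execution, from some time on, the set of anchors is constant, all anchors are sound, and every device is within distance $\sigma$ of an anchor. Every anchor performs infinitely many services.*

Fair service lets the anchors drive a synchronous machine spanning the network. A *bulk machine* has a control state $q$ and a register at each device, all of $O(b)$ bits. In one step, every device updates its register from $q$, its identifier, its input, its register and the set of its neighbours' registers. Then $q$ is updated from the disjunction of the first bits of all the new registers. Both updates are computable in space $O(b)$.

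**Lemma 4 (Bulk simulation).** *Let $b\ge\log\ell$. For every bulk machine there is an $O(b)$-bit program with the following property. Every execution has a prefix after which every continuation simulates infinitely many consecutive steps of the machine, starting from some configuration.*

**Theorem 5 (Exact power of self-stabilisation).** *Let $b\ge\log\ell$. Some $O(b)$-bit program self-stabilises to $f$ if and only if $f\in\mathrm{SPACE}(nb)$.*

**Corollary 6 (Resilience at constant memory overhead).** *Let $b\ge\log\ell$. Suppose that a deterministic synchronous algorithm with $O(b)$ bits per device converges to $f$ from a prescribed initial state. It may read its neighbours' identifiers and states individually, and each of its steps may take space $O(nb)$ to compute. Then some $O(b)$-bit program self-stabilises to $f$.*

**Theorem 7 (Leader election).** *There is an $O(\log\ell)$-bit self-stabilising program that elects the device of least identifier on every network. For large $\ell$, no program with at most $\frac14\log_2\ell$ bits elects a leader on all cycles of $n$ devices, for any $3\le n\le2^{\ell/2}$.*

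With the lower bound of [7], which also covers smaller identifier ranges, this gives the tight bound $\Theta(\log\log n)$ for identifiers of $\Theta(\log n)$ bits.

*Proofs.* See Appendix A.

**Remark 1 (Unknown identifier length).** For leader election, the identifiers may be integers of different lengths. Each device keeps an estimate of $\ell$, which it replaces by the maximum of that estimate, its neighbours' estimates and its own identifier length. The estimates converge to a common $\lambda\ge\ell$, after which the program for $\lambda$ stabilises on the padded identifiers. It uses $O(\log\lambda)$ bits, where $\lambda$ is either $\ell$ or a value written by a fault.

## 7 A Crowd-Monitoring Example

Consider a museum, as in [23], whose visitors and guides carry devices. Suppose that each guide should be warned when more than a tenth of all visitors are within twenty hops.

The usual field program sums values along a spanning tree, and stores counts and parent identifiers of $\Theta(\log n)$ bits. A Turing machine can compute each warning by a breadth-first search with $O(n+\log\ell)$ bits. By Theorem 5, the warnings can therefore be maintained with $O(\log\ell)$ bits per device, however dense the crowd.

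The same bound holds for marking the devices on shortest routes to an exit, or for selecting a smallest set of relays adjacent to everyone else. In each case the designer only has to bound the space of a sequential algorithm.

## 8 Conclusion and Future Work

From $\log\ell$ bits per device upwards, the only limit on self-stabilising field computation is the total memory of the network. Below that threshold, even leader election is impossible.

The main remaining question is time. Theorem 5 includes functions that are presumably not computable in polynomial time, but leader election might admit both optimal space and polynomially many rounds. The surveys used here are too slow to show this. We have also not treated directed or continually changing networks, unfair daemons, or devices without identifiers.

## A Appendix: Proofs of the Main Theorems

### A.1 Transactions

*Proof of Lemma 1.* An *epoch* for a set of devices is an interval containing a whole step of each of them. A *run* is a maximal interval during which a device is a runner. It is *proper* if it begins after $R$ epochs of the whole network have elapsed. There are finitely many improper runs.

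A *holder* is a runner past the tournament. For a given run, $z_s$ is its value at stage $s$, and $\tau_s$ is the time of the read in the step that leaves stage $s$. We first establish four facts.

**(F1) Sources.** A device showing $z>0$ at depth $d\ge1$ took it from a neighbour showing $z$ at depth $d-1$. Following these reads backwards gives a chain of $d$ links that ends at a runner, the *source*, within distance $d$. Suppose that $d$ epochs for the devices of the chain fit between times $t'$ and $t$. If the value is shown at $t$, then the source showed it at or after $t'$, because each link goes back at most to the start of one more epoch.

**(F2) Barriers.** *Suppose that a proper run of $c$ leaves stages $s,\dots,s+E$, all of range at least $k$. Then each device at distance $i\le k$ from $c$ performs, between $\tau_s$ and $\tau_{s+E}$, a step that writes $z_{s+E}$ with depth at most $i$.* In particular, this interval is an epoch for the $k$-ball.

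The case $i=0$ is clear. Otherwise fix a shortest path $c=p_0,\dots,p_i$, and let $s\le j\le s+E$. At time $t^1_j=\tau_j$, device $p_1$ shows $z_j$ with $e\ge r(z_j)-1$.

Suppose that at time $t^g_j$, device $p_g$ shows $z_j$ with $e\ge r(z_j)-g$. By rule 3 its depth is at most $g$. Let $S^g_j$ be the step that wrote this state, and let $t^{g+1}_j$ be the time of its read. If $g<i$, then $e\ge1$, so this read found $p_{g+1}$ showing $z_j$ with $e\ge r(z_j)-g-1$. All these steps exist because the run is proper.

The values $z_j$ are distinct. By induction on $g$, the steps $S^g_j$ are therefore distinct and occur in the order of $j$. Step $S^g_{j+1}$ writes after $t^g_j$, so $S^g_{j+2}$ reads after that time. Thus $t^{g+1}_{j+2}>t^g_j$. Since $2i\le E$, we obtain $t^{i+1}_{s+E}>\tau_s$. Hence $S^i_{s+E}$ is the required step.

**(F3) Progress.** *A runner cannot show $z$ forever if, from some time on, no device in its $r(z)$-ball shows a larger value.*

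Suppose that it does. By induction on $i\le r(z)$, each device at distance $i$ eventually always shows $z$ with depth at most $i$. Indeed, it is permanently offered $z$ at such a depth. It therefore abandons any run of smaller value and starts no new run. If it is a runner of value $z$, it either stays one or finishes and then takes the offer.

By induction on $k$, the devices at distance at most $r(z)-k$ then eventually have $e\ge k$. Taking $k=r(z)-1$ shows that the runner leaves its stage, a contradiction.

**(F4) Exclusion.** *Two distinct devices within distance $R$ are never holders at the same time, unless both runs are improper.*

Let $c$ be the device whose run began later, so that this run is proper. The other device $c'$ was a runner throughout $c$'s warm-up and tournament. By (F2), during that time $c'$ wrote $c$'s value for every tournament stage. A runner writes only its own values, so the two identifiers agree in every bit. This is impossible.

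**Improper runs leave the body.** Each improper run either ends or stays in one stage forever. Suppose that some stay forever in the body. Let $c$ have the largest value $z$ among them.

A larger value is a body value. If it is shown late in the $r$-ball of $c$, then by (F1) its source is a holder within distance $2r=R$ at a late time. By (F4) that run is improper, which contradicts the choice of $z$. Now (F3) gives a contradiction. So, by (F1), from some time on every body value has a proper run as its source.

**Proper bodies finish.** Let a proper run of $c$ be in its body. By (F2), there are $r$ epochs for the $R$-ball between $\tau_{E+\ell+1}$ and $\tau_J$.

Consider a body value now shown in the $r$-ball of $c$. Its chain lies in the $R$-ball. By (F1), its source was a holder at a time when $c$ was already a holder. By (F4), the source is this run of $c$. Thus no value larger than that of $c$ appears in the ball. The run is never overridden, and by (F3) it completes every stage.

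**Bodies execute the task.** Let $a$ be an active stage of a proper run. Consider any step that writes $z_a$ with this run as source. Its read is no earlier than $\tau_{a-1}$.

Its write precedes $\tau_{a+K}$. Indeed, the chain lies in the $r$-ball, and (F2) gives $r$ epochs for that ball between $\tau_{a+1}$ and $\tau_{a+K}$. By (F1), a later write would need the source to show $z_a$ at or after $\tau_{a+1}$, which it does not.

Hence the steps for each active stage lie in a window $[\tau_{a-1},\tau_{a+K}]$. Consecutive windows do not overlap, and all lie in $[\tau_J,\tau_M]$, when the initiator is a holder. We call this last interval the transaction. By (F4), overlapping transactions have disjoint $r$-balls.

Now consider a late transaction of $c$. By (F2), each device at distance $i\le r$ writes $z_a$ with depth at most $i$, at a time when $c$ is a holder. This step lies in a window of some proper run, whose initiator is a holder within distance $R$ of $c$. By (F4), it is the run of $c$. Depths are never smaller than distances from the source.

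It follows that the whole $r$-ball is blanked first. Then exactly the devices of the $\rho$-ball load, perform every round in order, and store. A round reads one register and writes the other, so repeating it within its window has no further effect. This proves (a).

**Parts (b) and (c).** Suppose that there are finitely many transactions. Then eventually no runner is in the body. If runners exist at arbitrarily late times, let $z$ be the largest value that they show at arbitrarily late times. By (F1), larger values eventually disappear everywhere. A runner showing $z$ after that can neither be overridden nor advance, contrary to (F3).

So eventually there are no runners, and by (F1) all values become $0$. Any later request would start a run, which proves (b). Every proper run begins with a request, which proves (c).

**Part (d).** Under its hypothesis, (F2) makes every device write different values infinitely often. So every improper run ends. Take a prefix containing these endings, $r$ further epochs of the network, and the ends of all bodies begun by then. The proof of (a) applies to every continuation of this prefix.

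Finally, $M$ is polynomial in $\ell$, $\rho$ and $T$, which gives the memory bound. ∎

### A.2 Canonical colours

We use the following result [20, Theorem 2.1]. *In a graph with distinct $\ell$-bit identifiers, a deterministic local process selects at least half of the vertices, so that every component of the selected set has diameter $O(\ell^3)$.* It is stated there for $\ell=O(\log n)$, but its proof uses only $n\le2^\ell$.

The process has $\ell$ phases. A phase builds a breadth-first forest of depth $O(\ell^3)$ from the current roots among the surviving vertices, and then performs $2\ell^2$ steps. In a step, certain subtrees propose to join adjacent trees. These subtrees are determined by the forest, the adjacencies and one bit of the root identifiers. Each tree compares the total size of its proposals with its own size, and the proposing subtrees are attached or deleted accordingly.

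We break all ties by least identifier. Repeating the process $\ell+1$ times on the vertices not yet selected gives the colouring.

*Proof of Lemma 2.* A cell has diameter at most $2\Lambda$. A path through at most $D+1$ cells can therefore be realised with at most $W$ edges.

The colouring of $\Gamma_k$ consists of $O(\ell^4)$ successive updates. After each, a vertex has an $O(\ell)$-bit label giving its colour, whether it survives, and its parent. The new label depends on the previous labels within distance $O(\ell^3)$. So the colour depends on a ball of polynomial radius in $\Gamma_k$. Adjacent roots are within distance $2\Lambda+1$, and a device's cell is determined by its $\Lambda$-ball. This gives $\kappa$.

One update requires searching walks of length $O(\ell^3)$, following parent pointers, and counting vertices. Given adjacency tests and the previous labels, this takes polynomial space in $\ell$, since vertices can be enumerated by running through all $\ell$-bit names. Recomputing previous labels recursively multiplies the space by $O(\ell^4)$.

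Cells and adjacency in $\Gamma_k$ are obtained from the queries by enumerating names. This takes $O(\ell)$ space, because all distances and radii can be capped at $2^\ell$. None of these bounds involves $L$. ∎

### A.3 Implementing the tasks

We check that the tasks of Section 5 need polynomially many rounds and $O(\log\ell)$-bit work registers. In a *flood*, a set of devices signals all devices within a given distance, in that many rounds. Each operation below is a polynomial sequence of floods.

- *Selecting the least marked identifier.* For each bit in turn, marked devices with bit $0$ flood the ball. If a flood occurs, marked devices with bit $1$ drop their mark.
- *Detecting crowding.* For each bit position and each bit value, the anchors with that bit flood to distance $\sigma$. An anchor is crowded exactly when some flood for the opposite of its own bit reaches it.
- *Accessing records.* Devices compute their distance from the nearest anchor. An uncrowded anchor reads, writes or tests layer $j$ by floods of range $j$. Different uncrowded anchors can do so in parallel.
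- *Computing on records.* With a constant number of scratch bits per device, an uncrowded anchor with non-empty layers can run a polynomial-time machine on $O(L)$ cells, keeping the head position in its work register.
- *Comparing records.* The initiator floods a word bit by bit, and each partner compares it with a field of its own record. Minima over partners are found by the elimination used for identifiers.
- *Answering survey queries.* The initiator floods a name bit by bit, so that the device of that name recognises itself. Further floods return its status and counter, measure its distance from another named device, or set its colours.

The margin $\sigma$ in the radius of the main task ensures that all the zones and short paths involved lie in its ball. The monitors use the same operations within their subgraphs. A sound, legible anchor reaches a device of each of its first $m$ layers, so it reads its true counter.

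### A.4 Fair service

*Proof of Lemma 3.* We work after the time given by Lemma 1(a) for the main instance. Whenever the subgraph of a monitor has become constant, we apply Lemma 1 to each of its components from that time on.

**Repairs cease.** Each deletion reduces the number of crowded anchors, and a creation crowds no anchor. So there are finitely many deletions, and hence finitely many creations. After that, an uncrowded anchor needs at most one repair of the third kind, because its zone meets no other and all writes set whole layers.

Thus the anchors become constant and $h$ converges. Let $I$ be the set of devices that initiate infinitely many main transactions. Eventually all main transactions are initiated in $I$, and nothing needs repair within distance $\rho_0$ of $I$. Members of $I$ therefore have $h<\infty$. By Lemma 1(c) they request infinitely often, so they are anchors, and their late transactions are services.

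**The set $I$ is not empty.** Otherwise the main data become constant. By Lemma 1(b), main requests cease. In particular $h<\infty$ everywhere, so an anchor exists.

A crowded anchor shares its component of the zone monitor with another anchor. In such a component, every anchor $B$ has another within distance $\sigma$ inside the component. To see this, follow a path from $B$ to another anchor until it first enters a different zone. Some anchor of the component initiates infinitely many monitor transactions, so it is eventually always `faulty` and requests. An uncrowded anchor with an unequal layer is the only anchor of its component, and it too is eventually always `faulty`. Hence all anchors are sound.

Let $B$ have the least counter, and fix $k$. The component of $B$ in monitor $k$ has infinitely many transactions. If all late ones found a device at distance $W+1$, some anchor would keep $\mathtt{wide}_k$ raised and would request. So infinitely many cover the component. Each late one clears $\mathtt{excused}_k$ at $B$, and no late transaction raises it. This holds for all three $k$, so $B$ requests forever, a contradiction.

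**If an anchor is starved, the counters freeze.** Suppose that the set $F$ of anchors outside $I$ is not empty.

Every $B\in I$ is joined to $F$ by a path of partners whose other members lie in $I$. Otherwise $B$ belongs to a set $C\subseteq I$ that is closed under partnership. A device at distance $\sigma+1$ from a member of $C$ has an anchor within distance $\sigma$, since no repair applies. That anchor is within distance $\Lambda$ of the member, so it belongs to $C$. By connectivity, every device is within distance $\sigma$ of $C$. Then every anchor is in $C$, contrary to $F\ne\emptyset$.

Counters in $F$ eventually can only decrease, so they become constant. Fix a path $B_0,B_1,\dots,B_j=B$ as above, with $j<n$, where $B_0\in F$ has final counter $a$. We claim that for $1\le i\le j$, from some time on:

(i) $x(B_i)\le a+i$ always;

(ii) $x(B_i)\ge a-i$ at the start of every service of $B_i$.

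For (i), a service of $B_i$ leaves $x(B_i)\le x(B_{i-1})+1$, and between its services this counter can only decrease. The claim follows by induction on $i$.

For (ii), a service starting with $x(B_i)<a-i$ leaves $x(B_{i-1})<a-(i-1)$. If $i=1$, this changes the constant counter of $B_0$. If $i>1$, the inequality persists until the next service of $B_{i-1}$, contrary to the induction hypothesis.

Suppose that $B$ wraps at a late service. Then $x(B_{j-1})=N$, so $N\le a+j-1$. The next service of $B$ starts with counter $0$, so $a\le j$ by (ii). Hence $N<2n\le2^{\ell+1}$, which is false. Thus wraps cease, and every late change sets a counter to one more than that of a partner.

Suppose that changes continue. Let $y$ be the least value to which some counter changes infinitely often, say that of $B$. Some partner of $B$ has counter $y-1$ at arbitrarily late times. By minimality of $y$, that counter is eventually constant.

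From then on, a service of $B$ gives $x(B)\le y$, and other services can only lower $x(B)$. Late changes to values below $y$ do not occur. So once $x(B)=y$ it never changes again, a contradiction. All counters therefore become constant.

**Frozen counters stop the requests.** Continue to assume $F\ne\emptyset$, and take $B\in I$ with final counter $x$. Its late counter steps change nothing. So all its partners have counters in $[x-1,x+1]$, and at least one has counter $x-1$.

The canonical colours are now fixed. Every anchor in $I$ has a partner, so it resets its survey infinitely often. After a late reset, the survey receives correct answers, writes only canonical colours, and runs to completion. Hence all colours become constant, and they are canonical within distance $W+1$ of $B$.

By Lemma 2, the component of $B$ in each colour monitor is then a canonical component of diameter at most $W$, or a single device. Every late transaction in it covers it, so all flags $\mathtt{wide}_k$ at $B$ are eventually cleared. Since $B$ is sound, its flag `faulty` is eventually cleared too.

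Let $k=(x-1)\bmod3$. There is a $k$-root within distance $\Lambda$ of $B$, so $B$ lies in the cell of some $k$-root $A$. This root is a partner of $B$, and so $x(A)=x-1$. Both anchors are sound. A shortest path between them has more than $2L+1$ edges and lies in the cell, so it makes both legible in monitor $k$.

Every late transaction in this component therefore raises $\mathtt{excused}_k$ at $B$. Thus $B$ eventually stops requesting, contrary to Lemma 1(c).

We conclude that $F=\emptyset$. Nothing needs repair within distance $\rho_0\ge\sigma+1$ of any anchor. So all anchors are sound and, by connectivity, every device is within distance $\sigma$ of one. ∎

### A.5 Bulk simulation

*Proof of Lemma 4.* By Lemma 3, the anchors eventually form a fixed network under partnership, with atomic and fair steps. This network is connected, since anchors covering two adjacent devices are equal or partners. The application step has two parts.

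**A spanning tree.** We use the standard rule (cf. [1]). Each record contains a triple $(\mathit{lead},\mathit{dist},\mathit{parent})$. An anchor $B$ takes the lexicographic minimum of $(\mathrm{id}_B,0,\mathrm{id}_B)$ and the triples $(\mathit{lead}_A,\mathit{dist}_A+1,\mathrm{id}_A)$ over partners $A$ with $\mathit{dist}_A<2^\ell$.

By induction on $k$, after $k$ rounds of services every triple with $\mathit{dist}<k$ names a real anchor at most $\mathit{dist}$ partnerships away. Eventually this holds for all triples. By induction on the distance from the anchor of least identifier, the triples then become those of a fixed breadth-first tree rooted there.

**Waves.** Each device holds two copies of its bulk register. Each anchor holds a control state $q$ and a parity $\pi$ in its own memory. Its record contains a phase $\varphi$ modulo $2^{\ell+1}$, a flag `done` and a result bit.

To *execute*, an anchor makes every device within distance $\sigma$ compute copy $\pi$ from the copies $1-\pi$, using $q$. The *result* of an anchor is the disjunction of its children's result bits and the first bits of copy $\pi$ within distance $\sigma$. The rules are:

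- A non-root whose phase differs from its parent's copies $(\varphi,q,\pi)$, clears `done`, and executes.
- Any other non-root sets `done` and stores its result, provided that all its children have its phase and are done.
- If all children of the root have its phase and are done, the root updates $q$ from its result, increments $\varphi$, flips $\pi$, and executes.

An anchor with no partner is the only anchor. It acts as a root without children, and does not use its record. The operations of Appendix A.3, with $O(b)$-bit floods for $q$, implement all these rules.

The root advances infinitely often. Otherwise its phase would spread down the tree, and `done` would return from the leaves. Non-roots only copy phases, so within $n$ advances the root takes a phase held by no other anchor. It can advance again only after every anchor has copied that phase.

In every later wave, each anchor executes exactly once, with the same $(q,\pi)$, before the root advances. No copy $1-\pi$ changes during the wave, so overlapping executions agree. Every device is covered, and the root obtains the correct disjunction. Each wave therefore performs one step of the bulk machine.

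**Closure and memory.** By Lemma 3, Lemma 1(d) applies to the main instance. The absence of anything to repair, the correct tree and the correctness of the waves are preserved by every order of atomic transactions. They therefore persist in every continuation of a sufficiently long prefix, and Lemma 3 gives infinitely many waves in each.

The program consists of five instances of Lemma 1, the variable $h$, the data and the flags. All radii and round counts are polynomial in $\ell$, so it uses $O(b+\log\ell)=O(b)$ bits. Its steps involve only these variables, single identifier bits, scans of the neighbours' states and the bulk updates. They are computable in space $O(b)$. ∎

### A.6 The main theorems

*Proof of Theorem 5.* Suppose first that an $O(b)$-bit program self-stabilises to $f$. Simulate its synchronous execution from the all-zero state. There are $2^{O(nb)}$ configurations, so after that many rounds the execution is on its final cycle, where the outputs equal $f$. The configuration and a round count take space $O(nb)$. Positions in the input take $O(\log n+\log\ell+\log b)=O(nb)$ bits.

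Conversely, let a Turing machine compute $f$ in space $O(nb)$. We describe a bulk machine whose outputs converge to $f$ from every configuration.

Each device holds $O(b)$ cells of the work tape, $O(b)$ bits of a global timer, and an output field. Blocks are ordered by identifier. A head position consists of one or two marked devices and an offset kept in the control state.

Using the global disjunction once per identifier bit, the bulk machine can select the least or greatest marked device. It can also announce a marked identifier, so that every device compares it with its own. It can thus move a mark to the next or previous device. Reading or writing a cell, reading an identifier or input bit, and testing adjacency of two marked devices take a constant number of steps.

To increment the timer, the least device whose block is not full increments its block, and all earlier devices clear theirs. If there is no such device, all blocks are cleared and the timer overflows. Each of these routines is a bounded loop driven by the control state, so it ends from any configuration.

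The bulk machine repeats the following loop. It increments the timer. On overflow, it resets the tape, the marks and the state of the Turing machine. Otherwise it simulates one step or, if the Turing machine has halted, copies the results to the output fields.

The Turing machine halts within $2^{O(nb)}$ steps, and we give the timer a longer period. From any configuration, the timer eventually overflows. The next simulation is correct and writes $f$, and every later write to the output fields repeats the same values.

Apply Lemma 4, letting each device output the field in copy $0$ of its register. After a sufficiently long prefix, these outputs equal $f$ in every continuation. ∎

*Proof of Corollary 6.* The simulation in the first paragraph of the preceding proof applies to the given algorithm, started in its prescribed state. So $f\in\mathrm{SPACE}(nb)$, and Theorem 5 applies. ∎

*Proof of Theorem 7.* Marking the least identifier is in $\mathrm{SPACE}(n\log\ell)$, so Theorem 5 gives the upper bound.

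The lower bound is the counting argument of [7]. On a cycle with equal inputs, the behaviour of a device with a given identifier is a table. It assigns a next state and an output bit to at most $8^b$ combinations of states. For $b\le\frac14\log_2\ell$ and large $\ell$, there are at most $2^{(b+1)8^b}\le2^{\ell/2}$ tables.

Hence at least $2^{\ell/2}$ identifiers share a table. Place $n$ of them on a cycle, start them in equal states, and schedule them synchronously. Their outputs remain equal forever, so there is never exactly one leader. ∎
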